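\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{ques}{Question}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Bad}{\mathscr B}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ord}{\operatorname{ord}}

\title[Hyperbolic orbifolds on $2n+1$ hyperplanes]{Hyperbolic orbifolds on $2n+1$ hyperplanes, with multiplicities independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $m_0$ such that, for every $n$ and almost every arrangement of $2n+1$ hyperplanes in $\P^n$, the associated Campana orbifold is Kobayashi-hyperbolic as soon as the multiplicities are at least $m_0$. The number of hyperplanes is optimal. For this number, the classical theorem of Cartan and Nochka requires multiplicities at least $2n+2$, and for special arrangements in general position the multiplicities must indeed grow with $n$. The exceptional arrangements form a closed set whose Hausdorff codimension is at least a constant times $n$. As an application, almost every intersection of $n$ diagonal hypersurfaces of degree $m\geq m_0$ in $\P^{2n}$ is Kobayashi-hyperbolic.
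\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Omitted hyperplanes and ramified hyperplanes}
Picard's theorem has the following extension to all dimensions (see \cite{Gre72}).

\begin{theo}[Bloch, Cartan, Green]
An entire curve in $\P^n$ which omits $2n+1$ hyperplanes in general position is constant.
\end{theo}

In dimension one, Nevanlinna showed that the three values need not be omitted: it suffices that they are taken only with multiplicity at least $4$. In higher dimension, this leads to the orbifold curves of Campana. It is convenient to allow curves lying in the boundary.

\begin{defi}
Let $\mathscr A$ be an arrangement of hyperplanes $H_i=\{\ell_i=0\}$ in $\P^n$. A holomorphic map $f$ from a disc or from $\C$ to $\P^n$ is an \emph{$m$-curve} for $\mathscr A$ if each $\ell_i(f)$ either vanishes identically or has only zeros of multiplicity at least $m$.
\end{defi}

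If an entire curve spans a $k$-plane and lies in no $H_i$, the truncated Second Main Theorem of Cartan and Nochka \cite{Noc83} for $2n+1$ hyperplanes reads $k\,T_f(r)\leq\sum_iN_f^{[k]}(r,H_i)+S_f(r)$. Applied on each stratum of the arrangement, it gives the following.

\begin{theo}[Cartan, Nochka]
For $2n+1$ hyperplanes in general position in $\P^n$ and $m\geq 2n+2$, every entire $m$-curve is constant.
\end{theo}

Under the sole assumption of general position, $m$ has to grow with $n$. Indeed, the osculating hyperplanes of a rational normal curve are in general position, and this curve is an $n$-curve for all of them.

\subsection*{Hyperbolicity of generic arrangements}
One can hope for much more when the arrangement is generic. Darondeau and Rousseau \cite{DR20} approached the problem through the positivity of the orbifold cotangent bundle. Their result was then improved by D\'erand \cite{Der24}.

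\begin{theo}[Darondeau--Rousseau, D\'erand]
The orbifold defined by $d$ general hyperplanes of multiplicity $m$ in $\P^n$ has ample cotangent bundle modulo boundary, and its Fermat cover is Kobayashi-hyperbolic, if $d\geq\binom{n+2}{2}$ and $m\geq 2n+2$. The same holds if $d\geq4n-2$ and $m\geq 2n$.
\end{theo}

Here the multiplicity is again linear in $n$. Moreover, D\'erand shows that this ampleness property requires $4n-2$ hyperplanes, so that it is not available for $2n+1$ of them when $n\geq2$.

A different method was recently introduced by Guo, Hou and Xie \cite{GHX26}. It deforms the equation of a hypersurface and dispenses with jet differentials.

\begin{theo}[Guo--Hou--Xie]
For $n$ large, almost every hypersurface of degree $d\geq2n-2$ in $\P^n$ is Kobayashi-hyperbolic, and so is the complement of almost every hypersurface of degree $d\geq 2n+1$.
\end{theo}

Their proof discards $O(d\log d)$ deformation directions, a loss which is small against the dimension $\binom{n+d}{n}$ of the space of equations. Arrangements of $2n+1$ hyperplanes have only $n^2$ moduli, and each equation has degree one. The paper \cite{GHX26} also announces extensions to orbifold contact conditions and to several boundary components, which we have not seen.

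\subsection*{Main results of the paper}
We show that, for generic arrangements with the least possible number of hyperplanes, the multiplicity does not have to depend on the dimension.

\begin{mainthm}\label{A}
There are absolute constants $m_0$ and $c>0$ with the following property. For every $n\geq1$, among the arrangements of $2n+1$ hyperplanes in general position in $\P^n$, those which admit a non-constant entire $m_0$-curve form a closed subset of real Hausdorff codimension at least $cn$.
\end{mainthm}

Two hyperbolicity statements follow.

\begin{mainthm}\label{B}
Let $n\geq1$ and $d\geq 2n+1$. For $(H_1,\dots,H_d)$ in an open set of full measure, and for all multiplicities $m_i\in[m_0,\infty]$, the orbifold $\bigl(\P^n,\sum_i(1-1/m_i)H_i\bigr)$ is Kobayashi-hyperbolic.
\end{mainthm}

\begin{mainthm}\label{C}
Let $n\geq1$. For $(a_{ji})$ in an open set of full measure, and for every integer $m\geq m_0$, the Fermat cover
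\[
\bigl\{\,x_{n+j}^m=a_{j0}x_0^m+\dots+a_{jn}x_n^m,\quad j=1,\dots,n\,\bigr\}\subset\P^{2n}
\]
is a smooth Kobayashi-hyperbolic variety of dimension $n$.
\end{mainthm}

The number $2n+1$ cannot be lowered, one must have $m_0\geq4$, and the order of magnitude of the codimension in Theorem~\ref{A} is the right one (\S\ref{ss:opt}). We do not determine the best $m_0$; the value coming from the proof is very large. We also do not prove that the exceptional set lies in a proper algebraic subset.

The framework of the proof is that of \cite{GHX26}. From there we take the approximation of discs by finitely many parameters, the use of a B\'ezout identity to prevent common zeros, the volume--degree estimate that produces infinitesimal deformations (a quantitative Sard lemma, in the spirit of \cite{Yom83}), and the passage to heights on the carrier of a limit current. Two ingredients are specific to the present problem.

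First, we parametrize ramified discs so that their \emph{distinct zeros} are essentially the only non-linear variables. The number of lost deformation directions then drops to $O(n\log m/m)$, which is less than $n/10$ for a fixed large $m$.

Second, we prove a height inequality with absolute constants for the remaining directions. It places the curve in a slowly moving line. This line meets $2n+1$ hyperplanes in at least three points, and we conclude by differentiating a three-term relation, as in the theorem of Mason and Stothers. The emergence of a line from a deformation argument goes back, for algebraic curves, to Voisin \cite{Voi96} and Clemens--Ran \cite{CR04}. The use of currents lifted to the projectivized tangent bundle is due to McQuillan \cite{McQ98}.

\subsection*{Organization of the paper}
In \S\ref{s:discs}, we extract from an entire curve a sequence of discs with uniform growth estimates.

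In \S\ref{s:def}, we show that a large set of exceptional arrangements yields discs with many infinitesimal deformations of small growth.

In \S\ref{s:height}, we recall the heights attached to a closed positive current and prove the height inequality.

In \S\ref{s:proof}, we pass to the limit and prove Theorem~\ref{A}.

In \S\ref{s:appl}, we deduce Theorems~\ref{B} and~\ref{C} and discuss optimality.

\section{Orbifold curves and model discs}\label{s:discs}

\subsection{Setting and notation}
Put $V=\C^{n+1}$, $q=2n+1$, $S=(V^*)^n$ and $p=\dim S=n(n+1)$. To $a=(a_1,\dots,a_n)\in S$ we attach the linear forms
\[
\ell_i=x_i\quad(0\leq i\leq n),\qquad \ell_{n+j}=a_j\quad(1\leq j\leq n).
\]
Let $S^\circ\subset S$ be the open set where any $n+1$ of these forms are independent. Let $\Bad_m\subset S^\circ$ be the set of $a$ admitting a non-constant entire $m$-curve. The natural map from $\mathrm{PGL}(V)\times S^\circ$ to the space of ordered arrangements in general position is a surjective submersion. It therefore suffices to prove Theorem~\ref{A} for $\Bad_{m_0}\subset S^\circ$.

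We write $D_R=\{|z|<R\}$, and $\mathcal M_R(u)$ for the mean of $u$ on $|z|=R$. We normalize $dd^c\log|z|=\delta_0$, so that the Fubini--Study form $\omega=dd^c\log\|x\|$ has mass one on lines. The \emph{Riesz mass} of a subharmonic function $u$ is the mass of $dd^cu$. The letter $C$ denotes absolute constants, which may change from line to line. In particular they depend neither on $n$ nor on $m$.

\begin{lemm}\label{l:brody}
The set $\Bad_m$ is closed in $S^\circ$, and each $a\in\Bad_m$ admits a non-constant entire $m$-curve with bounded derivative. If $a\in S^\circ\setminus\Bad_m$, the $m$-curves $D_1\to\P^n$ have uniformly bounded derivative at $0$.
\end{lemm}

\begin{proof}
By the theorem of Hurwitz, a locally uniform limit of $m$-curves, for a convergent sequence of arrangements, is an $m$-curve for the limit arrangement. The last two assertions follow from Brody's reparametrization lemma \cite{Bro78}. This lemma also lets us normalize the curves by $\sup\|f'\|=\|f'(0)\|=1$. The first assertion then follows from Ascoli's theorem.
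\end{proof}

\subsection{Discs with uniform growth}
The area of an entire curve may be very unevenly distributed. Composing with a suitable exponential removes this difficulty, and it preserves $m$-curves.

\begin{lemm}\label{l:model}
There is an absolute constant $C_0\geq1$ with the following property. Let $f\colon\C\to\P^n$ be non-constant with bounded derivative, let $J\geq1$, and put $\zeta_l=8e^{2\pi il/J}$. For infinitely many integers $t$, there are an entire function $\varphi$ and a holomorphic lift $F\colon D_{1000}\to V\setminus0$ of $f\circ\varphi$ such that
\begin{equation}\label{e:model}
\begin{gathered}
\bigl|\log\|F\|\bigr|\leq C_0t\ \text{ on }D_{1000},\qquad \|F\|\leq1\ \text{ on }D_1,\\
\frac1J\sum_{l=1}^J\log\|F(\zeta_l)\|\geq t.
\end{gathered}
\end{equation}
\end{lemm}

We call such an $F$ a \emph{model of level $t$}.

\begin{proof}
Let $A(x)$ be the supremum of the $f^*\omega$-areas of the discs of radius $e^x$. It is positive, non-decreasing, and $O(e^{2x})$. Put $I(x)=\int_{-\infty}^xA$, so that $I(x)\to\infty$. A covering argument gives $A(x)\leq25A(x-1)\leq 25I(x)$. Hence the logarithmic derivative $\sigma=A/I$ of $I$ is at most $25$.

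Put $\lambda(x)=250/\sigma(x)\geq10$ and $L=250\cdot1001$. We claim that there are arbitrarily large $x$ with
\begin{equation}\label{e:growth}
I\bigl(x+1001\lambda(x)\bigr)\leq e^{2L}I(x).
\end{equation}
Indeed, the interval $[x,x+1001\lambda(x)]$ has length $L/\sigma(x)$. If \eqref{e:growth} fails at $x$, this interval contains a point where $\sigma>2\sigma(x)$. If it failed at every large $x$, then $\sigma$ would be unbounded.

Fix $x$ satisfying \eqref{e:growth}, and put $t=\lfloor I(x)\rfloor$. Choose a disc of radius $e^x$ and area at least $A(x)/2$, and a point $z_0$ at distance $2e^x$ from its center. The map $\varphi(z)=z_0+e^{x+\lambda z}$, restricted to $D_1$, covers this disc at least $\lfloor\lambda/2\pi\rfloor\geq\lambda/4\pi$ times. So the area of $f\circ\varphi$ on $D_1$ is at least $\lambda A(x)/8\pi\geq t$.

The image $\varphi(D_{1000})$ lies in the disc of center $z_0$ and radius $\rho=e^{x+1000\lambda}$. On this disc, choose the lift of $f$ whose log-norm is minus the Green potential of $f^*\omega$. The Green function is at most $\log(2\rho/|z-\zeta|)$, so this potential is at most $I(\log2\rho)\leq e^{2L}I(x)$. Composing with $\varphi$, we get a lift $F$ of $f\circ\varphi$ such that $u=\log\|F\|$ satisfies $-Ct\leq u\leq0$ on $D_{1000}$.

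Write the Poisson integral of $u$ on $D_2$ as $\operatorname{Re}\sum_k\psi_kz^k$, with $\psi_0=\mathcal M_2(u)$. Then $|\psi_k|\leq Ct2^{-k}$. Truncating at a large absolute degree gives a polynomial $\psi$ with $|\psi|\leq Ct$ on $D_{1000}$ and $u\leq\operatorname{Re}\psi+t/10$ on $D_1$. Replace $F$ by $e^{-\psi-t/10}F$. The first two conditions in \eqref{e:model} now hold, and by Jensen's formula
\[
\mathcal M_8(\log\|F\|)=\mathcal M_8(u)-\mathcal M_2(u)-t/10\geq t\log4-t/10\geq t.
\]
The last condition holds after a rotation of the variable.
\end{proof}

\section{Infinitesimal deformations of ramified discs}\label{s:def}

Identify $S^*$ with $V\otimes\C^n$, so that $F\otimes e_j$ is the functional $b\mapsto b_j(F)$. Put
\[
U=S^*\oplus\C^q,\qquad r=q+\lfloor n/10\rfloor\leq 3.1\,n.
\]
In this section we prove the following statement.

\begin{prop}\label{p:def}
For every $\beta\in(0,1)$ there are an integer $m\geq800$ and $c\in(0,1)$, depending only on $\beta$, with the following property. Suppose that, for some $n$, the set $\Bad_{m^2}$ has Hausdorff dimension greater than $2p-cn$. Then, for infinitely many $t$, there exist
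\begin{itemize}
\item a point $a$ in a fixed compact subset of $S^\circ$;
\item a finite branched Galois cover $\Sigma\to D_{24}$ and a holomorphic map $g\colon\Sigma\to\C^q$, such that $g'=dg/dz$ is holomorphic and the Galois group multiplies the coordinates of $g$ by $m$-th roots of unity;
\item holomorphic maps $w_1,\dots,w_r\colon D_{24}\to U$;
\end{itemize}
for which, with $F=(g_0^m,\dots,g_n^m)$ and $W=\langle w_1,\dots,w_r\rangle$, the following hold.
\begin{enumerate}
\item[(i)] $e^{-\beta t}\leq\|g\|\leq e^{\beta t}$ and $\|g'\|\leq e^{\beta t}$. Moreover $\|w_l\|,\|w_l'\|\leq e^{2\beta t}$ and $\|w_1\wedge\dots\wedge w_r\|\geq e^{-2\beta rt}$.
\item[(ii)] The Riesz mass of $\log\|g\|$ on $D_{16}$ is at least $t/6m$.
\item[(iii)] For $1\leq j\leq n$, uniformly on $D_{24}$ as $t\to\infty$,
\[
|g_{n+j}^m-a_j(F)|+\operatorname{dist}(F\otimes e_j,W)=o(\|F\|).
\]
\end{enumerate}
\end{prop}

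\subsection{A quantitative Sard lemma}

\begin{lemm}\label{l:sard}
Let $N\geq2$, and let $\mathcal G$ be the graph of a polynomial map from $\C^p\oplus\C^{N-p}$ to a finite-dimensional Hermitian space. The ambient space carries the orthogonal sum of the Hermitian norms. Let $\pr\colon\mathcal G\to\C^p$ be the projection. Let $E\subset\C^p$ be a compact set of positive volume, such that each fiber over $E$ contains a point of norm at most $1/N$. Then there is $x\in\pr^{-1}(E)$ with $\|x\|<1$ at which the singular values $s_1,\dots,s_p\leq1$ of $d\pr$ satisfy
\[
\prod_ls_l^2\geq\frac{\vol(E)}{16\,\pi^p\deg\mathcal G}.
\]
\end{lemm}

\begin{proof}
Let $v_k=\pi^k/k!$ be the volume of the unit ball of $\C^k$. We use Lelong's monotonicity theorem twice (\cite[Ch.~III, \S5]{Dem}). The part of $\mathcal G$ in the unit ball has volume at most $v_N\deg\mathcal G\leq\pi^pv_{N-p}\deg\mathcal G$. Each fiber over $E$ has volume at least $(1-1/N)^{2N}v_{N-p}\geq v_{N-p}/16$ in this ball. By the coarea formula, the integral of $\prod s_l^2$ over the part of $\pr^{-1}(E)$ in the unit ball is at least $\vol(E)\,v_{N-p}/16$.
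\end{proof}

\subsection{Proof of Proposition~\ref{p:def}}
Put $M=6C_0+2$. The number $J$ of Lemma~\ref{l:model} will be an absolute constant, fixed in Step~5. None of the constants $C$ depends on $J$ or $\beta$. We take $m$ so large that $C/m<\beta$ for the finitely many constants $C$ below; a further condition on $m$ and $c$ appears in Step~4.

Choose a compact set $E\subset\Bad_{m^2}$ of positive $(2p-cn)$-dimensional Hausdorff content. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $t\to\infty$, and may depend on $n$, $m$ and $E$.

Let $E_t$ be the set of $a\in E$ for which some $m^2$-curve has a model of level $t$. By Lemmas~\ref{l:brody} and~\ref{l:model}, every $a\in E$ lies in infinitely many $E_t$. Hausdorff content is countably subadditive, so the contents of the $E_t$ have a divergent sum. Hence $E_t$ has content at least $t^{-2}$ for infinitely many $t$. Fix such a large $t$, and choose a model $\hat F$ for each $a\in E_t$. Write $\hat F_i=\ell_i(\hat F)$ for $0\leq i\leq 2n$.

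\medskip\noindent\emph{Step 1. Factorization.}
If $|\hat F_i|\leq e^{-(M+1)t}$ on $D_{100}$, replace $\hat F_i$ by $0$, and put $\hat P_i=0$ and $\hat Q_i=\hat U_i=1$. On $D_{100}$, this changes $\log\|\hat F\|$ by $o(1)$, and the relations $\hat F_{n+j}=a_j(\hat F)$ remain true up to $O(e^{-(M+1)t})$.

For the other indices, there is $z_i\in D_{100}$ with $|\hat F_i(z_i)|>e^{-(M+1)t}$. By Jensen's formula, $\hat F_i$ has at most $Ct$ zeros in $D_{200}$, counted with multiplicity. Every integer at least $m^2$ is a non-negative integral combination of $m$ and $m+1$. So we can write
\[
\hat F_i=\hat P_i^{\,m}\,\hat Q_i^{\,m+1}\,\hat U_i,
\]
where $\hat P_i,\hat Q_i$ are monic polynomials with roots in $D_{200}$, of degree at most $\nu=\lceil Ct/m\rceil$, and $\hat U_i$ has no zero in $D_{200}$. There is an absolute constant $C_1$ such that $|\hat P_i|,|\hat Q_i|\leq e^{C_1t/m}$ on $\overline D_{25}$.

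The maximum principle gives $|\hat U_i|\leq e^{Ct}$ on $D_{1000}$, and we have $|\hat U_i(z_i)|\geq e^{-Ct}$. By the inequalities of Harnack and Borel--Carath\'eodory, a branch of $\log\hat U_i$ is bounded by $Ct$ on $D_{150}$.

\medskip\noindent\emph{Step 2. Freezing the units.}
On $D_{100}$, the function $\log\hat U_i$ is determined up to $t^{-4}$ by $O(\log t)$ Taylor coefficients, each known to a precision polynomial in $1/t$. To determine the vectors $\hat F(\zeta_l)$ up to a relative error $t^{-4}$ requires only polynomially many cases. We can thus split $E_t$ into $e^{O(\log^2t)}$ classes, in each of which these data agree to the stated precision.

One class $E_t'$ has content at least $e^{-o(t)}$. Let $U_i$ and $v_l$ be the units $\hat U_i$ and the vectors $\hat F(\zeta_l)$ of one of its members. For every member of the class,
\[
\hat U_i=(1+\hat\kappa_i)U_i,\qquad \hat\kappa_i=O(t^{-4})\ \text{ on }D_{100}.
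\]

\medskip\noindent\emph{Step 3. A graph of small degree.}
Put $N_0=\lceil(M+6C_0+1)t\rceil$. We take as variables
\begin{itemize}
\item $a\in S$, and polynomials $P_i,Q_i$ of degree at most $\nu$, for $0\leq i\leq 2n$;
\item polynomials $\kappa_0,\dots,\kappa_{2n}$ and $\gamma=(\gamma_0,\dots,\gamma_n)$ of degree at most $N_0$.
\end{itemize}
Put
\[
F_i^0=P_i^mQ_i^{m+1}U_i,\qquad F_i=(1+\kappa_i)F_i^0,\qquad R_j=a_j(F)-F_{n+j},
\]
where $F=(F_0,\dots,F_n)$, and likewise $F^0=(F^0_0,\dots,F^0_n)$. Let $\mathcal G$ be the graph with coordinates
\begin{gather*}
t^{-2}a,\qquad t^{-2}e^{-C_1t/m}P_i,\qquad t^{-2}e^{-C_1t/m}Q_i,\qquad t\kappa_i,\qquad t^{-2}e^{-5C_0t}\gamma,\\
e^{Mt}R_j,\qquad t\,(\gamma\cdot F^0-1),\qquad t^{-2}F^0|_{|z|=1},\qquad t\,\frac{F^0(\zeta_l)-v_l}{\|v_l\|}.
\end{gather*}
The second line is a polynomial function of the first, with values in a finite-dimensional space. Functions are given the $L^2$ norm on the circle $|z|=25$, except for $F^0|_{|z|=1}$, which is given the $L^2$ norm on the unit circle.

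The first group of variables has dimension $N_1=p+2q(\nu+1)$. The total dimension $N$ is at most $Cnt$. We have $N_1\leq Cnt/m$ and $N/N_1\leq Cm$. Every coordinate of $\mathcal G$ has degree at most $2m+2$ in the first group of variables, and degree at most \emph{one} in the second group. Cut $\mathcal G$ by $N$ general affine hyperplanes. The bihomogeneous B\'ezout theorem gives
\begin{equation}\label{e:deg}
\deg\mathcal G\leq\binom N{N_1}(2m+2)^{N_1}\leq\exp\Bigl(Cnt\,\frac{\log m}{m}\Bigr).
\end{equation}

Put $\eta=e^{-(M+C_0+1)t}$, and let $E''$ be the closed $\eta$-neighborhood of $E_t'$. It lies in a fixed compact subset of $S^\circ$. We claim that the fiber of $\mathcal G$ over each point of $E''$ contains a point of norm $O(t^{-2})$, hence of norm at most $1/N$.

Start with $a\in E_t'$ and take $P_i=\hat P_i$, $Q_i=\hat Q_i$. Then $F^0_i=\hat F_i/(1+\hat\kappa_i)$ on $D_{100}$. Put $\phi_i=\overline{F_i^0}/\|F^0\|^2$ for $0\leq i\leq n$, and solve $\partial\psi_{ik}/\partial\bar z=\phi_i\,\partial\phi_k/\partial\bar z$ on $D_{90}$ by the Cauchy transform. The functions
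\[
\hat\gamma_i=\phi_i+\sum_k(\psi_{ik}-\psi_{ki})F_k^0
\]
are holomorphic on $D_{90}$ and satisfy $\hat\gamma\cdot F^0=1$. By \eqref{e:model} and Cauchy's estimates, $\hat\gamma=O(e^{5C_0t})$.

Take for $\kappa$ and $\gamma$ the Taylor polynomials of degree $N_0$ of $\hat\kappa$ and $\hat\gamma$. On $\overline D_{25}$, we then have $R_j=O(e^{-(M+1)t})$ and $\gamma\cdot F^0-1=O(e^{-t})$. All the other coordinates are $O(t^{-2})$ by \eqref{e:model} and Steps~1 and~2. Moving $a$ by $2\eta$ changes $R_j$ by $O(e^{-(M+1)t})$. This proves the claim.

\medskip\noindent\emph{Step 4. Selecting a point with many deformations.}
Considering a maximal $\eta$-separated subset of $E_t'$, we find $\vol(E'')\geq\eta^{cn}e^{-o(t)}$. The scaling of $a$ by $t^{-2}$ affects this only by a factor $e^{-o(t)}$. By Lemma~\ref{l:sard} and \eqref{e:deg}, there is a point $x\in\mathcal G$ of norm less than $1$, lying over $E''$, at which
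\[
\prod_ls_l^2\geq\exp\Bigl(-Cnt\Bigl(\frac{\log m}{m}+c\Bigr)\Bigr).
\]
Choose $m$ large and $c$ small, depending only on $\beta$, so that $C(\log m/m+c)<\beta/5$. Since $s_l\leq1$, fewer than $n/10$ of the $s_l$ are less than $e^{-\beta t}$.

Consequently there are a subspace $B\subset S$ of codimension $\lfloor n/10\rfloor$ and a linear map $B\to T_x\mathcal G$, which lifts each $b\in B$ to a tangent vector of norm at most $e^{\beta t}\|b\|$ with $\dot a=b$. We denote by a dot the derivative along this tangent vector. From now on, all the variables take their values at $x$.

\medskip\noindent\emph{Step 5. The disc.}
On $D_{24}$, a function and its derivative are bounded by a constant times its norm. Since $\|x\|<1$, we have on $D_{24}$
\[
|P_i|,|Q_i|,|P_i'|,|Q_i'|\leq e^{Ct/m},\qquad \kappa_i,\kappa_i'=O(1/t),\qquad R_j=O(e^{-Mt}).
\]
We also have $\gamma\cdot F^0=1+O(1/t)$ and $\gamma=O(t^2e^{5C_0t})$. Hence
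\begin{equation}\label{e:size}
e^{-6C_0t}\leq\|F\|\leq e^{Ct}.
\end{equation}
In particular $R_j=o(\|F\|)$, which is the first half of (iii), and $F_i=O(\|F\|)$ for all $i$.

Let $\Sigma\to D_{24}$ be the Galois cover obtained by adjoining the $m$-th roots of the non-zero $Q_i$. Put
\[
g_i=P_i\,Q_i\,Q_i^{1/m}\bigl((1+\kappa_i)U_i\bigr)^{1/m},
\]
so that $g_i^m=F_i$. Differentiating this formula shows that $g_i'$ is holomorphic on $\Sigma$ and bounded by $e^{Ct/m}$; here we use $U_i'/U_i=O(t)$. Moreover $\log\|g\|=\frac1m\log\|F\|+O(1)$. With \eqref{e:size}, this gives the bounds on $g$ in (i).

Let $u=\log\|F\|$. The last two kinds of coordinates of $\mathcal G$ give
\[
\mathcal M_1(u)\leq O(\log t),\qquad \frac1J\sum_lu(\zeta_l)\geq t-O(1).
\]
The average of the Poisson kernels of $D_{16}$ at the points $\zeta_l$ differs from $1$ by at most $2^{2-J}$. The function $u$ is subharmonic and $|u|\leq Ct$. So, for a large absolute constant $J$, we get $\mathcal M_{16}(u)\geq0.9\,t$. Jensen's formula now bounds the Riesz mass of $\log\|g\|$ on $D_{16}$ from below by $0.8\,t/(m\log16)$. This proves (ii).

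\medskip\noindent\emph{Step 6. The moving subspace.}
For $b\in B$, we have $\dot F_i=G_i\,u_i(b)$, where
\[
G_i=P_i^{m-1}Q_i^mU_i,\qquad
u_i(b)=(1+\kappa_i)\bigl(mQ_i\dot P_i+(m+1)P_i\dot Q_i\bigr)+P_iQ_i\dot\kappa_i .
\]
Thus $u_i$ is a holomorphic map from $D_{24}$ to $B^*$, and $u_i$, $u_i'$ are bounded by $e^{(\beta+C/m)t}$. Since $|G_i|=|F_i^0|^{1-1/m}|Q_iU_i|^{1/m}$, the estimate \eqref{e:size} gives
\[
|G_i|\leq e^{Ct/m}\|F\|\leq e^{\beta t}\|F\|.
\]
Differentiating the definition of $R_j$, we obtain
\begin{equation}\label{e:jacobi}
b_j(F)+\sum_{i=0}^na_{ji}G_iu_i(b)-G_{n+j}u_{n+j}(b)=\dot R_j=O\bigl(e^{(\beta-M)t}\|b\|\bigr).
\end{equation}
The right-hand side is $o(\|F\|\,\|b\|)$.

Extend $u_i$ by zero on the orthogonal complement of $B$. Let $\varepsilon_0,\dots,\varepsilon_{2n}$ be the standard basis of $\C^q$. Take for $w_1,\dots,w_r$ the $q$ vectors
\[
\bigl(u_i,\ e^{-2\beta t}\varepsilon_i\bigr)\in S^*\oplus\C^q,
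\]
followed by an orthonormal basis of the annihilator of $B$ in $S^*$. The bounds on the $w_l$ in (i) are clear. The added components change \eqref{e:jacobi} by $O(e^{-2\beta t}\max|G_i|)=o(\|F\|)$. Hence $F\otimes e_j$ is at distance $o(\|F\|)$ from $W$. This proves (iii), and the proposition.\qed

\section{A height inequality}\label{s:height}

\subsection{Heights attached to a current}
The material of this subsection is essentially that of \cite[\S4]{GHX26}; we include the arguments. All currents are positive and of bidimension $(1,1)$. We use two standard facts (\cite[Ch.~III, \S2]{Dem}). By the Skoda--El Mir theorem, a closed current of locally finite mass outside an analytic set has a closed extension by zero. By the support theorem, a closed current carried by a submanifold is a current on this submanifold.

\begin{lemm}\label{l:dec}
A closed current $T$ on a projective manifold is a countable sum of closed currents $T_Z$, where $Z$ is an irreducible subvariety, $T_Z$ is carried by $Z$, and $T_Z$ puts no mass on proper subvarieties of $Z$.
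\end{lemm}

\begin{proof}
Suppose that $T$ charges no subvariety of dimension less than $k$. Then distinct irreducible $k$-dimensional subvarieties meet in null sets, so only countably many of them are charged. The restrictions of $T$ to these are closed, by the Skoda--El Mir theorem. Subtract them, and proceed by induction on $k$.
\end{proof}

Fix such a current $T_Z\neq0$, and put $K=\C(Z)$. A non-zero tuple $x$ of elements of $K$ defines a rational map $[x]$ to a projective space. Its \emph{height} is
\[
h(x)=\int[x]^*\omega\wedge T_Z\ \geq0,
\]
where the integral is taken over a smooth Zariski open set on which $[x]$ is defined.

\begin{lemm}\label{l:height}
Heights are finite. Given finitely many tuples, there are a smooth projective model $Z'$ of $Z$ and weights $\mu_\Gamma\geq0$, indexed by its prime divisors, such that each of these tuples satisfies
\begin{equation}\label{e:height}
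h(x)=\sum_\Gamma\mu_\Gamma\max_i(-\ord_\Gamma x_i).
\end{equation}
\end{lemm}

\begin{proof}
Represent $[x]$ by a tuple $s$ of sections of an ample line bundle on the ambient manifold, with positive curvature form $\theta$. The forms $\theta+\frac12dd^c\log(\|s\|^2+\varepsilon)$ are semipositive and cohomologous to $\theta$. As $\varepsilon\to0$, they tend to $[x]^*\omega$ on $Z\setminus\{s=0\}$. Fatou's lemma gives $h(x)\leq\langle T_Z,\theta\rangle$.

Choose $Z'\to Z$ on which the given tuples define morphisms. Applying the preceding bound to an embedding of $Z'$, we see that $T_Z$ lifts to a current of finite mass on a Zariski open subset of $Z'$. Let $T'$ be its extension by zero, which is closed. Put $\mu_\Gamma=\langle T',c_1(\Gamma)\rangle$. Then \eqref{e:height} computes $\langle T',c_1([x]^*\mathcal O(1))\rangle=h(x)$.

Finally, let $s$ be the canonical section of $\mathcal O(\Gamma)$, and let $\theta$ be the curvature of a smooth metric on this bundle. Then
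\[
\theta+\tfrac12dd^c\log(\|s\|^2+\varepsilon)\geq\frac{\varepsilon}{\|s\|^2+\varepsilon}\,\theta.
\]
Since $T'$ does not charge $\Gamma$, dominated convergence gives $\mu_\Gamma\geq0$.
\end{proof}

Formula \eqref{e:height} gives the usual rules.
\begin{itemize}
\item $h(x\otimes y)=h(x)+h(y)$, and $h\bigl((x_i^m)_i\bigr)=m\,h(x)$.
\item If a non-zero tuple $y$ is given by complex polynomials which are homogeneous of degree $d_k$ in the tuple $x^{(k)}$ for each $k$, then $h(y)\leq\sum_kd_k\,h(x^{(k)})$.
\item For $\phi\in K$, put $h(\phi)=h(1,\phi)$. This function is subadditive for sums and products, and is invariant under inversion.
\end{itemize}
The height of a subspace of $K^N$ is the height of its Pl\"ucker tuple. It equals the height of the annihilator. It does not increase under a constant linear map which is injective on the subspace.

\begin{lemm}\label{l:gr}
Let $W$ be a subspace of $(V_1\oplus\dots\oplus V_k)\otimes K$, where the $V_j$ are complex vector spaces. Let $\gr_jW$ be the projection to $V_j\otimes K$ of $W\cap(V_1\oplus\dots\oplus V_j)\otimes K$. Then
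\[
\sum_j\dim\gr_jW=\dim W,\qquad\sum_jh(\gr_jW)\leq h(W).
\]
\end{lemm}

\begin{proof}
Take a basis of $W$ adapted to the filtration, and put $d_j=\dim\gr_jW$. The component of the Pl\"ucker vector of $W$ in $\bigotimes_j\Lambda^{d_j}V_j$ is the tensor product of the Pl\"ucker vectors of the $\gr_jW$.
\end{proof}

\subsection{Slowly moving lines}
Let $K_0\subset K$ be a subfield containing $\C$. Let $\partial$ be a $\C$-derivation of $K$ such that
\begin{equation}\label{e:const}
\phi\in K_0\ \text{ and }\ \partial\phi=0\quad\Longrightarrow\quad h(\phi)=0.
\end{equation}

\begin{prop}\label{p:ineq}
Let $a\in S^\circ$ and $m\geq800$. Let $g\in K_0^q$ be such that $g\wedge\partial g\neq0$, and put $F=(g_0^m,\dots,g_n^m)$. Let $W\subset U\otimes K$ be an $r$-dimensional subspace defined over $K_0$, with basis $w_1,\dots,w_r$. Assume that
\[
g_{n+j}^m=a_j(F)\quad\text{and}\quad F\otimes e_j\in W\qquad(1\leq j\leq n).
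\]
Consider the subspaces
\[
\tau=\langle g,\partial g\rangle,\qquad
\Theta=\bigl\langle w_l\otimes g,\ \partial(w_l\otimes g)\ :\ 1\leq l\leq r\bigr\rangle,
\]
of dimensions $2$ and $2r$. Then
\[
m\,h(g)\leq\frac{110}{n}\,h(\Theta)+6\,h(\tau).
\]
\end{prop}

\begin{proof}
We have $g_i^m=\ell_i(F)$ for all $i$, so $h(F)=m\,h(g)$. Rescaling $g$ or $\partial$ changes neither $\tau$ nor $\Theta$. So we may assume that $g_k=1$ and $\partial g_{k'}=1$ for some indices $k$, $k'$. Then $1$ and the $\partial g_i$ are Pl\"ucker coordinates of $\tau$, and
\begin{equation}\label{e:g}
h(g_i)\leq h(g),\qquad h(\partial g_i)\leq h(\tau).
\end{equation}

\smallskip\noindent\emph{Step 1. Finding a line.}
For a subspace $E$, let $E^{[1]}$ be the span of the pairs $(v,\partial v)$ and $(0,v)$, for $v\in E$. It has dimension $2\dim E$. Lemma~\ref{l:gr} gives $2h(E)\leq h(E^{[1]})$.

Write the elements of $U\otimes K^q$ as $y=(y_0,\dots,y_{2n})$, with $y_i\in U\otimes K$. The linear map $y\mapsto(y_{k'}-g_{k'}y_k,\ y_k)$ sends $w\otimes g$ to $(0,w)$, and $\partial(w\otimes g)$ to $(w,\partial w)$. So it maps $\Theta$ isomorphically onto $W^{[1]}$. Its coefficients are linear in $(1,g_{k'})$. Therefore
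\begin{equation}\label{e:theta}
\vartheta:=\frac1n\,h(W^{[1]})\leq\frac1n\bigl(h(\Theta)+2r\,h(g)\bigr)\leq\frac1n\,h(\Theta)+7h(g).
\end{equation}

Decompose $U=(V\otimes e_1)\oplus\dots\oplus(V\otimes e_n)\oplus\C^q$, and decompose $U\oplus U$ accordingly. For $j\leq n$, put $E_j=\gr_jW\subset V\otimes K$. This subspace is defined over $K_0$ and contains $F$. The derivation preserves the filtration, so an adapted basis of $W$ shows that $\gr_j(W^{[1]})=E_j^{[1]}$. By Lemma~\ref{l:gr},
\[
\sum_{j=1}^n\dim E_j\leq r\leq2.1\,n+1,\qquad\sum_{j=1}^nh(E_j^{[1]})\leq n\vartheta.
\]
At least $9n/10$ indices $j$ satisfy $h(E_j^{[1]})\leq10\vartheta$. If all of these had $\dim E_j\geq3$, then $\sum\dim E_j\geq2.8\,n$. This is impossible for $n\geq2$, and for $n=1$ we have $\dim V=2$. Hence there is a subspace $E\ni F$, defined over $K_0$, with
\[
\dim E\leq2,\qquad h(E^{[1]})\leq10\vartheta,\qquad h(E)\leq5\vartheta.
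\]

We shall prove that
\begin{equation}\label{e:goal}
h(F)\leq55\,\vartheta+3h(\tau)+3h(g).
\end{equation}
By \eqref{e:theta}, this gives $(m-388)h(g)\leq\frac{55}{n}h(\Theta)+3h(\tau)$, and the proposition follows since $m\geq800$. If $\dim E=1$, then $h(F)=h(E)$ and \eqref{e:goal} is clear. Assume that $\dim E=2$.

\smallskip\noindent\emph{Step 2. Three points on the line.}
By general position, a non-zero vector of $V\otimes K$ is killed by at most $n$ of the forms $\ell_i$. There are $2n+1$ forms, so no two non-zero vectors of $E$ can account for all of them. It follows that three of the forms have pairwise independent restrictions to $E$. Relabel them $\ell_1,\ell_2,\ell_3$, and put $F_i=\ell_i(F)=g_i^m$. On $E$, we have a relation
\[
\alpha_1\ell_1+\alpha_2\ell_2+\alpha_3\ell_3=0,\qquad\alpha_i\in K_0^\times,\quad\alpha_3=1.
\]

The constant map $\ell=(\ell_1,\ell_2,\ell_3)$ is injective on $E$, and $\alpha$ spans the annihilator of $\ell(E)$. So $h(\alpha)\leq5\vartheta$. Likewise $h(\ell(E)^{[1]})\leq10\vartheta$. The annihilator of $\ell(E)^{[1]}$ is spanned by $(\alpha,0)$ and $(\partial\alpha,\alpha)$. Its Pl\"ucker coordinates include $1$ and the $\partial\alpha_i$. Thus
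\begin{equation}\label{e:alpha}
h(\alpha_i)\leq5\vartheta,\qquad h(\alpha_2/\alpha_1)\leq5\vartheta,\qquad h(\partial\alpha_i)\leq10\vartheta.
\end{equation}

Let $\pi_E\in\Lambda^2V\otimes K$ be a Pl\"ucker vector of $E$. The contraction of $\pi_E$ with $F_1\ell_2-F_2\ell_1$ is a non-zero multiple of $F$. Hence
\begin{equation}\label{e:lift}
h(F)\leq h(E)+h(F_1,F_2).
\end{equation}
If one of $F_1,F_2,F_3$ is zero, we may label it $F_1$. Then $h(F_1,F_2)=0$ and we are done.

\smallskip\noindent\emph{Step 3. Differentiating the relation.}
Otherwise, put
\[
X_i=\alpha_ig_i^m\in K_0^\times,\qquad y_i=\frac{\partial X_i}{X_i}=\frac{\partial\alpha_i}{\alpha_i}+m\,\frac{\partial g_i}{g_i}.
\]
By \eqref{e:g} and \eqref{e:alpha}, we have $h(y_i)\leq15\vartheta+h(\tau)+h(g)$. Moreover
\[
X_1+X_2+X_3=0,\qquad y_1X_1+y_2X_2+y_3X_3=0.
\]
If $y_1=y_2$, then $h(X_1/X_2)=0$ by \eqref{e:const}. If not, then $[X_1:X_2]=[y_3-y_2:y_1-y_3]$. In both cases
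\[
h(X_1/X_2)\leq h(y_1)+h(y_2)+h(y_3)\leq45\vartheta+3h(\tau)+3h(g).
\]
Finally, $h(F_1,F_2)\leq h(X_1/X_2)+5\vartheta$. Together with \eqref{e:lift}, this gives \eqref{e:goal}.
\end{proof}

\section{Non-existence of ramified entire curves}\label{s:proof}

We now prove Theorem~\ref{A}. Closedness is contained in Lemma~\ref{l:brody}. It remains to bound the dimension.

The Green function of $D_{24}$ is bounded below on $\overline D_{16}\times\overline D_{18}$. So there is an absolute constant $C_*\geq1$ with the following property:
\begin{equation}\label{e:riesz}
\parbox{0.82\textwidth}{if $u\leq A$ is subharmonic on $D_{24}$, and $u\geq-A$ at some point of $D_{16}$, then the Riesz mass of $u$ on $D_{18}$ is at most $C_*A$.}
\end{equation}
Put $\beta=10^{-5}/C_*$. Let $m$ and $c$ be given by Proposition~\ref{p:def}, and put $m_0=m^2$. Suppose that, for some $n$, the dimension of $\Bad_{m_0}$ exceeds $2p-cn$. Take the data of Proposition~\ref{p:def} along a sequence $t\to\infty$ for which $a$ converges in $S^\circ$. From now on $a$ denotes the limit.

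\subsection{Lifting the discs}
Let $X_0=\P^{2n}\times\Gr(r,U)$, and let $X_1\to X_0$ be the bundle of tangent lines $L\subset TX_0$. Let $X_1^\circ\subset X_1$ be the open set where $L$ has non-zero projection to $T\P^{2n}$. Differentiating along $L$ in the formulas of Proposition~\ref{p:ineq} defines a morphism $(\tau,\Theta)$ on $X_1^\circ$. Its graph lies in
\[
X=X_1\times\Gr(2,\C^q)\times\Gr(2r,U\otimes\C^q).
\]
The map $([g],W)\colon\Sigma\to X_0$ lifts canonically to a holomorphic map $\Phi_t\colon\Sigma\to X$, with values in the closure of this graph. Let $\omega_g$, $\omega_\tau$, $\omega_\Theta$ be the pull-backs to $X$ of the Fubini--Study forms, the Grassmannians being embedded by Pl\"ucker coordinates.

We divide all integrals on $\Sigma$ by the degree of $\Sigma\to D_{24}$. The norms of the tuples below are Galois-invariant. So the area of the map defined by such a tuple is at most the Riesz mass of its log-norm, viewed on $D_{24}$.

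By (ii), for $t$ large there is a point of $D_{16}$ at which $\|g\wedge g'\|\geq\|g\|^2\geq e^{-2\beta t}$. By (i), we have $\|g\wedge g'\|\leq e^{2\beta t}$ everywhere. By \eqref{e:riesz}, the $\omega_\tau$-area over $D_{18}$ is at most $2C_*\beta t$.

Put $\Omega=w_1\wedge\dots\wedge w_r$. The subspace $\Theta$ has Pl\"ucker vector
\[
\Xi=\bigwedge_l(w_l\otimes g)\wedge\bigwedge_l(w_l\otimes g)'.
\]
Hadamard's inequality and (i) give $\|\Xi\|=O(e^{6\beta rt})$. Splitting $\C^q=\C g\oplus g^\perp$ gives $\|\Xi\|\geq\|\Omega\|^2\|g\wedge g'\|^r$. This is at least $e^{-6\beta rt}$ at the point found above. Since $7r\leq22n$, the $\omega_\Theta$-area over $D_{18}$ is at most $22C_*\beta nt$.

The lift to $X_1$ is described by the tuples $g\otimes\Omega$ and $(g\otimes\Omega)\wedge(g\otimes\Omega)'$. They are bounded by $e^{O(t)}$, and the second has norm at least $\|\Omega\|^2\|g\wedge g'\|$. By \eqref{e:riesz} again, the total area of $\Phi_t$ over $D_{18}$ is $O(t)$.

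\subsection{The limit current}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $D_{16}$, and compactly supported in $D_{18}$. Define currents on $X$ by
\[
\langle T_t,\theta\rangle=\frac1t\int_\Sigma\chi\,\Phi_t^*\theta.
\]
Their masses are bounded. For a smooth $1$-form $\theta$, Stokes' theorem and the Cauchy--Schwarz inequality give $\langle T_t,d\theta\rangle=O(t^{-1/2})$. Any weak limit $T$ is therefore closed and positive. It has the following properties.
\begin{enumerate}
\item[(a)] By (iii), $T$ is supported on the algebraic set where $g_{n+j}^m=a_j(F)$ and $F\otimes e_j\in W$ for all $j$, with $F=(g_0^m,\dots,g_n^m)$. It is also supported on the closure of the graph of $(\tau,\Theta)$.
\item[(b)] Let $\mathcal D\subset TX$ be the subbundle of vectors whose image in $TX_0$ lies in $L$. Then $T\wedge i\theta\wedge\bar\theta=0$ for each local $(1,0)$-form $\theta$ vanishing on $\mathcal D$, since $\Phi_t^*\theta=0$.
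\item[(c)] By (ii) and the area estimates,
\[
\Bigl\langle T,\ m\,\omega_g-\frac{110}n\,\omega_\Theta-6\,\omega_\tau\Bigr\rangle\geq\frac16-2432\,C_*\beta>0.
\]
\end{enumerate}

Decompose $T$ by Lemma~\ref{l:dec}. For at least one summand $T_Z$, the pairing in (c) is positive. In terms of the heights on $K=\C(Z)$, this means that
\begin{equation}\label{e:gap}
m\,h(g)>\frac{110}n\,h(\Theta)+6\,h(\tau).
\end{equation}
The support of $T_Z$ is Zariski dense in $Z$. So the relations in (a) hold on $Z$. Property (b) is inherited by $T_Z$, because $T_Z\leq T$.

Write $T_Z$ as a measurable field of semipositive Hermitian tensors against its trace measure. By (b) and the support theorem, these tensors involve only directions in $\mathcal D\cap TZ$, almost everywhere. Now $h(g)>0$ by \eqref{e:gap}. So $\mathcal D\cap TZ$ has non-zero projection to $T\P^{2n}$ on a subset of $Z_{\mathrm{reg}}$ of positive mass. Such a subset is Zariski dense, and the condition is constructible. Hence it holds at the generic point of $Z$.

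We can therefore choose a rational vector field $\partial$ on $Z$ which lies in $\mathcal D$ and satisfies $g\wedge\partial g\neq0$. Its image in $TX_0$ spans $L$. In particular the generic point of $Z$ lies over $X_1^\circ$, and the coordinates $\tau$ and $\Theta$ on $Z$ are given by the formulas of Proposition~\ref{p:ineq}.

Let $K_0\subset K$ be the function field of the image of $Z$ in $X_0$. The point $[g]$ and the subspace $W$ are defined over $K_0$. If $\phi\in K_0$ and $\partial\phi=0$, then $d\phi$ vanishes on $L$, hence on $\mathcal D\cap TZ$, over a Zariski open subset of $Z$. Thus $[1:\phi]^*\omega\wedge T_Z=0$ there, and $h(\phi)=0$. This is \eqref{e:const}.

All the hypotheses of Proposition~\ref{p:ineq} are satisfied, and its conclusion contradicts \eqref{e:gap}. Theorem~\ref{A} is proved.\qed

\section{Applications to complex hyperbolicity}\label{s:appl}

\subsection{Orbifolds and Fermat covers}
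The Kobayashi pseudo-distance of an orbifold is the largest pseudo-distance for which orbifold maps from the unit disc do not increase distances \cite{CW09}. It is defined outside the components of infinite multiplicity. The orbifold is Kobayashi-hyperbolic when it is a distance.

\begin{proof}[Proof of Theorem~\ref{B}]
Consider the arrangements in general position whose first $2n+1$ members are not exceptional in Theorem~\ref{A}. They form an open set of full measure. For such an arrangement and $m_i\geq m_0$, every orbifold disc is an $m_0$-curve for the first $2n+1$ hyperplanes. By Lemma~\ref{l:brody} and the homogeneity of the disc, its derivative is uniformly bounded with respect to the Poincar\'e and Fubini--Study metrics. So the Kobayashi pseudo-distance dominates a positive multiple of the Fubini--Study distance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Take $a\in S^\circ\setminus\Bad_{m_0}$. At each point of the variety, at least $n+1$ coordinates are non-zero. By general position and the Jacobian criterion, it is smooth of dimension $n$. The map $[x]\mapsto[x_0^m:\dots:x_n^m]$ is finite, and it sends entire curves to $m$-curves. Hence all entire curves are constant, and Brody's theorem \cite{Bro78} applies.
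\end{proof}

\begin{rema}
The set $S^\circ\setminus\Bad_{m_0}$ is open and dense, so it contains rational points. Thus the hyperbolic varieties of Theorem~\ref{C} can be defined over $\mathbb Q$, by equations whose degree does not depend on $n$.
\end{rema}

\subsection{Optimality}\label{ss:opt}
Given $2n$ hyperplanes in general position, split them into two groups of $n$. The line through the two points of intersection meets the arrangement only at these points. So the complement contains $\C^*$, and no multiplicities make the orbifold hyperbolic.

With one more hyperplane, the same line meets the arrangement in three points. The derivative of the equianharmonic Weierstrass function takes three values only with multiplicity $3$. Hence $\Bad_3=S^\circ$, and $m_0\geq4$.

Finally, let $n\geq m_0$. Fix a rational normal curve in a linear subspace $\P^{m_0}\subset\P^n$, together with $2n+1$ of its osculating hyperplanes in $\P^{m_0}$. The arrangements in $\P^n$ which cut out these hyperplanes form a subvariety of complex codimension $m_0(2n+1)$. Its general member is in general position, and admits the rational normal curve as an $m_0$-curve. So the real codimension of the exceptional set lies between $cn$ and $6m_0n$.

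\begin{ques}
Does Theorem~\ref{A} hold with $m_0=4$, as in Nevanlinna's theorem?
\end{ques}

\begin{ques}
Is the exceptional set of Theorem~\ref{A} contained in a proper algebraic subset?
\end{ques}

\end{document}
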